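# Shrinking targets without monotonicity and an invariance principle on Cantor sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Baker's conjecture that, for the middle-third Cantor measure, the orbit $2^nx$ obeys the Lebesgue shrinking-target law for arbitrary radii and arbitrary moving centres. We also obtain an asymptotic formula for the number of hits. We then couple a Cantor-random point with a Lebesgue-random point so that their orbit counts agree up to $O(N^{1/2-1/250})$. This gives the central limit theorem asked for by Chow and Yu, and the exact law of the iterated logarithm for the discrepancy. The results hold for all pairs of multiplicatively independent bases.

## 1. Introduction

Throughout, $a,b\ge2$ are multiplicatively independent integers, $Tz=az$ on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and $\lambda$ is Lebesgue measure. The measure $\mu$ is the law of
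$$x=\sum_{k\ge1}X_kb^{-k},$$
where the $X_k\in\{0,\dots,b-1\}^d$ are i.i.d. and their support lies in no affine hyperplane. The *Cantor measure* is the case $d=1$, $b=3$, with $X_k$ uniform on $\{0,2\}$.

### Previous results

Cassels [Ca] and Schmidt [Sc] proved that almost every point of the Cantor set is normal in base 2. Finer questions are harder because $\widehat\mu$ does not tend to zero, so results that assume Fourier decay, such as [PVZZ], do not apply.

**Conjecture** (Baker [Ba, Conjecture 1.2]). *Let $\mu$ be the Cantor measure, and let $\psi:\mathbb N\to[0,\infty)$ and $z_n\in\mathbb T$ be arbitrary. The set of $x$ with $\|2^nx-z_n\|\le\psi(n)$ infinitely often has measure $0$ if $\sum\psi(n)<\infty$, and measure $1$ otherwise.*

The Lebesgue analogue is a theorem of Philipp [Ph]. The case of monotone $\psi$ and $z_n=0$ is Velani's conjecture. After partial results in [ACY, Ba, ABCY, DLWW, Bn], it was recently proved by Chow and Yu [CY]. To my knowledge their results are the strongest known. For $b\ge3$ prime and $b\nmid a$, they prove:

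* the zero–one law for $\|a^nx\|<\psi(n)$ with $\psi$ non-increasing, in every dimension;
* for $d=1$ and $f\in C^2$, that $\sum_{n<N}f(a^nx)=N\int f\,d\lambda+O(N^{1/2+\varepsilon})$ for $\mu$-almost every $x$.

In [CY, §1.4] they ask whether monotonicity can be dropped, whether multiplicative independence of the bases suffices, and whether a central limit theorem holds. We remove the monotonicity and primality hypotheses from the two results above, and we prove the central limit theorem. We do not address their remaining question, on general self-similar measures.

### New results

An *arc* is any connected subset of $\mathbb T$, and a *box* is a product of $d$ arcs.

**Theorem A.** *Let $B_1,B_2,\dots$ be arbitrary boxes and put $\Psi(N)=\sum_{n\le N}\lambda(B_n)$. If $\Psi$ is bounded, then for $\mu$-almost every $x$ we have $T^nx\in B_n$ only finitely often. Otherwise, for every $\varepsilon>0$ and $\mu$-almost every $x$,*
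$$\#\{n\le N:T^nx\in B_n\}=\Psi(N)+O\big(\Psi(N)^{1/2}(\log\Psi(N))^{3/2+\varepsilon}\big)\qquad(N\to\infty).$$
*In particular, Baker's conjecture is true.*

Theorem A follows from a comparison whose total error over all times is finite. Write $\operatorname{Cov}_\nu(A,A')=\nu(A\cap A')-\nu(A)\nu(A')$. With suprema over all boxes, put
$$\alpha_n=\sup_B|\mu(T^{-n}B)-\lambda(B)|,\qquad \beta_{n,n'}=\sup_{B,B'}\big|(\operatorname{Cov}_\mu-\operatorname{Cov}_\lambda)(T^{-n}B,T^{-n'}B')\big|.$$

**Theorem B.** $\sum_n\alpha_n<\infty$ *and* $\sum_{n,n'}\beta_{n,n'}<\infty$.

**Theorem C.** *Let $d=1$. There are random variables $x\sim\mu$ and $y\sim\lambda$ on one probability space such that, almost surely,*
$$\sup_{I\text{ arc}}\big|\#\{n<N:T^nx\in I\}-\#\{n<N:T^ny\in I\}\big|=O(N^{1/2-1/250}).$$

**Corollary D.** *Let $d=1$.*

1. *Let $f$ be real, of bounded variation, with $\int f\,d\lambda=0$. Under $\mu$, the sum $N^{-1/2}\sum_{n<N}f\circ T^n$ converges in law to the centred normal distribution with variance $\int f^2d\lambda+2\sum_{n\ge1}\int f\cdot f\circ T^n\,d\lambda$.*
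2. *Let $D_N(x)$ be the discrepancy of $(T^nx)_{n<N}$. For $\mu$-almost every $x$,*
$$\limsup_{N\to\infty}\frac{ND_N(x)}{\sqrt{2N\log\log N}}=\Sigma_a,$$
*where $\Sigma_a$ is the Lebesgue-almost-sure value found by Fukuyama [Fu]. In particular, $\Sigma_2=\sqrt{42}/9$.*

### Method and credit

Our treatment of pairs of times resembles the Borel–Cantelli argument of Chaika and Fairchild [CF] for gaps between saddle connections. They split pairs of times at a separation logarithmic in the target size, and use mixing only for the far pairs. The pairs that mixing misses are so few that a crude estimate with a small power saving controls them.

We use a similar split, with Fourier estimates for both near and far pairs, and a crude estimate to smooth indicators (Lemma 7 and Proposition 8). However, $\mu$ is not $T$-invariant, so mixing can also fail at arithmetically exceptional times. The main new step, Theorem 6, shows that these times are also few. At accuracy $e^{-K}$ there are only $\exp(O(\log^2K))$ of them in all of $\mathbb N$.

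Stewart's theorem was first applied to this problem in [ACY]. The persistence of long digit gaps under multiplication by $a$ is also used in [CY], together with the structure of $(\mathbb Z/b^k\mathbb Z)^\times$. We replace that modular input by a recursion that halves the number of digits. Conditioning on base-$b$ digits appears in [Ho, CY]. Section 4 uses Lindeberg's method and the coupling scheme of Berkes and Philipp [BP].

Constants may depend on $a,b,\mu$ and on indicated subscripts. We write $\theta=\log_ba$, which is irrational.

## 2. Sums of powers of $a$ with few digits in base $b$

### 2.1 The digit support

Put $\eta=1/(b+1)$. For real $\xi$ define
$$S(\xi)=\{k\in\mathbb Z:\|\xi b^{-k}\|\ge\eta\},\qquad s(\xi)=\#S(\xi),\qquad w(\xi)=\#\big(S(\xi)\cap[1,\infty)\big).$$
For an integer $m\ge1$, let $\mathrm{DC}_b(m)$ be the number of pairs of adjacent distinct digits of $m$ in base $b$.

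**Lemma 1.**

(a) *If $S(\xi)$ misses the integer interval $[k-G,k]$, then $\|\xi b^{-k}\|<\eta b^{-G}$.*

(b) *If $\xi\ne0$, then $S(\xi)\neq\emptyset$ and $\max S(\xi)>\log_b|\xi|$. If also $s(\xi)<\infty$, then $\xi\in b^{\min S(\xi)-1}\mathbb Z$.*

(c) *If $U\in b^k\mathbb Z$ and $|V|<\eta b^k$, then $S(U)\subset(k,\infty)$, $S(V)\subset(-\infty,k)$, and $S(U+V)=S(U)\sqcup S(V)$.*

(d) *We have $w(\xi+\xi')\le2w(\xi)+2w(\xi')+1$. For integers $L\ge 0$ and $|h|\le b^L$, we have $w(h\xi)\le(L+1)w(\xi)+L$. Also $w(\xi b^{-k})\le w(\xi)$ for $k\ge0$, and $w(\xi)\le1$ if $|\xi|\le1$.*

(e) $\mathrm{DC}_b(m)\le2w(m)$.

*Proof.* (a) If $\|t\|<\eta$, then $b\|t\|<1-\eta$. So if also $\|bt\|<\eta$, then $\|bt\|=b\|t\|$. Iterate this.

(b) Let $k$ be largest with $|\xi|b^{-k}\ge\eta$. Then $|\xi|b^{-k}<1-\eta$, so $k=\max S(\xi)>\log_b|\xi|$. For the second claim let $G\to\infty$ in (a).

(c) The two inclusions are clear. For $l\le k$ we have $\|(U+V)b^{-l}\|=\|Vb^{-l}\|$. For $l>k$, the number $Ub^{-l}\in b^{k-l}\mathbb Z$ is at distance at least $\eta b^{k-l}$ from $\mathbb Z\pm\eta$, since $b+1$ is coprime to $b$. This distance exceeds $|V|b^{-l}$. Hence $l\in S(U+V)$ if and only if $l\in S(U)$.

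(d) If $k-1,k\notin S(\xi)\cup S(\xi')$, then (a) gives $\|(\xi+\xi')b^{-k}\|<2\eta/b\le\eta$. If $S(\xi)$ misses $[k-L,k]$, then (a) gives $k\notin S(h\xi)$. These facts give the first two inequalities. The other two are immediate.

(e) If the digits of $b^{k-1}$ and $b^{k-2}$ differ, where $k\ge2$, then $\|mb^{-k}\|\ge b^{-2}>\eta/b$. By (a), $k-1$ or $k$ lies in $S(m)$. ∎

In the rest of this section $K,L\ge1$ are integers. A *multiplier* is an integer $h$ with $1\le|h|\le b^L$.

The next lemma says that a long gap splits a number into two parts, and that the splitting persists even when the multiplier changes.

**Lemma 2.** *Let $h_0$ be a multiplier, and suppose $S(h_0\xi)$ misses an integer interval $[k-G,k]$ with $G\ge8KL$. Using Lemma 1(a), write*
$$\xi=u+v,\qquad h_0u\in b^k\mathbb Z,\qquad |h_0v|<\eta b^{k-G}.$$
*Let $h$ be a multiplier and let $0\le i\le G/(4\theta)$ be an integer. If $S(h\xi a^i)$ has at most $K$ elements in $[k-G,k]$, then*
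$$S(h\xi a^i)=S(hua^i)\sqcup S(hva^i),\qquad S(hua^i)\subset(k-G,\infty).$$

*Proof.* The interval $[k-G/2,k]$ contains at least $4KL\ge(K+1)(L+1)$ integers. So it contains an integer interval $[l-L,l]$ that misses $S(h\xi a^i)$. By Lemma 1(a), $\|h\xi a^ib^{-l}\|<\eta b^{-L}$. Also
$$|hva^i|b^{-l}<\eta b^{L+(k-G)+G/4-l}\le\eta b^{L-G/4}\le\eta b^{-L}.$$
Thus $\|hua^ib^{-l}\|<2\eta b^{-L}<1/|h_0|$. But $hua^ib^{-l}\in h_0^{-1}\mathbb Z$, so this number is an integer. Now apply Lemma 1(c) with $l$ in place of $k$. ∎

### 2.2 The recursion

Let $\operatorname{cov}_L(E)$ be the least number of intervals of length $L$ needed to cover $E\subset\mathbb R$. In Propositions 3–5 we assume
$$K\ge2,\qquad 3\le N\le e^{K^2}.$$
Their bounds are uniform in $L$.

**Proposition 3.** *For rational $u\ne0$, let $F(u,K)$ be the set of integers $j\in[0,N]$ such that $s(hua^j)\le K$ for some multiplier $h$. Then, uniformly in $u$,*
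$$\operatorname{cov}_LF(u,K)\le\exp(C\log^2K).$$

*Proof.* Fix $N,L$ and put $R(Q)=\sup_u\operatorname{cov}_LF(u,Q)$. By Lemma 1(b), $R(0)=0$. We claim that for integers $Q\ge1$,
$$R(Q)\ll Q^2+Q\log N\cdot R(\lfloor Q/2\rfloor).\tag{1}$$
For $Q\le K$ this gives $R(Q)+1\le CK^3(R(\lfloor Q/2\rfloor)+1)$. The proposition then follows after at most $\log_2K+1$ iterations.

*The support is wide.* For each prime $p\mid b$, define a homomorphism $\mathbb Q^\times\to\mathbb R$ by
$$\Delta_p(\zeta)=\log_b|\zeta|-\frac{\operatorname{ord}_p\zeta}{\operatorname{ord}_pb}.$$
Suppose $\zeta\ne0$ and $s(\zeta)<\infty$. Lemma 1(b) gives $\zeta\in\mathbb Z[1/b]$ and $\operatorname{diam}S(\zeta)+1\ge\Delta_p(\zeta)$ for every $p\mid b$. Since $|\zeta|\ge\prod_{p\mid b}p^{\operatorname{ord}_p\zeta}$, some $p\mid b$ has $\Delta_p(\zeta)\ge0$. For that prime,
$$\operatorname{diam}S(\zeta)+1\ge|\Delta_p(\zeta)|.$$

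We have $\Delta_p(a)\ne0$ because $\theta$ is irrational, and $\Delta_p(h)=O(L)$ for every multiplier $h$. Put
$$z_p=-\Delta_p(u)/\Delta_p(a),\qquad\rho(j)=\min_{p\mid b}|j-z_p|.$$
If $j\in F(u,Q)$, with multiplier $h_0$, we obtain
$$\operatorname{diam}S(h_0ua^j)\ge c\rho(j)-CL.\tag{2}$$

*Splitting at a gap.* Let $C_1$ be a large constant. The $j$ with $\rho(j)<C_1Q^2L$ are covered by $O(Q^2)$ intervals of length $L$.

Take any other $j\in F(u,Q)$. By (2), strictly between two consecutive elements of $S(h_0ua^j)$ there is an integer interval $[k-G,k]$ with $G\gg\rho(j)/Q$ and $G\ge8QL$. Write $ua^j=u'+v'$ as in Lemma 2. Both parts are rational. Both are nonzero by Lemma 1(c), since the support has elements on both sides of the gap.

Suppose $j+i\in F(u,Q)$, with multiplier $h$, and $0\le i\le G/(4\theta)$. Lemma 2 gives $s(hu'a^i)+s(hv'a^i)\le Q$. Hence
$$i\in F(u',\lfloor Q/2\rfloor)\cup F(v',\lfloor Q/2\rfloor).$$
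So for a constant $c'>0$,
$$\operatorname{cov}_L\big(F(u,Q)\cap[j,\,j+c'\rho(j)/Q]\big)\le2R(\lfloor Q/2\rfloor).\tag{3}$$

*Covering.* Cover these remaining $j$ by intervals as in (3), always starting at the least uncovered one. Fix $p$ and a power of two $Y\ge1$. The starting points with $\rho(j)=|j-z_p|\in[Y,2Y)$ are $c'Y/Q$-separated and lie in an interval of length $4Y$. So there are $O(Q)$ of them. As $j$ ranges over $[0,N]$, only $O(\log N)$ values of $Y$ occur for each $p$. This proves (1). ∎

**Proposition 4.** *For real $\xi\ge1$, let $E(\xi,K)$ be the set of integers $j\in[0,N]$ such that $w(h\xi a^j)\le K$ for some multiplier $h$. Then, uniformly in $\xi$,*
$$\operatorname{cov}_LE(\xi,K)\le\exp(C\log^2K).$$

*Proof.* Let $C_1$ be a large constant. The $j<C_1K^2L$ need $O(K^2)$ intervals.

Take any other $j\in E(\xi,K)$, with multiplier $h_0$. Then $[1,\theta j]$ contains an integer interval $[k-G,k]$ missing $S(h_0\xi a^j)$, with $G\gg j/K$ and $G\ge8KL$. Write $\xi a^j=u+v$ as in Lemma 2. The rational number $u$ is nonzero, because $\max S(h_0\xi a^j)>\theta j\ge k$.

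Suppose $j+i\in E(\xi,K)$, with multiplier $h$, and $0\le i\le G/(4\theta)$. Lemma 2 gives
$$S(hua^i)\subset S(h\xi a^{j+i})\cap[1,\infty),$$
so $i\in F(u,K)$. As before, $O(K\log N)$ such ranges cover all remaining $j$. Apply Proposition 3 in each range. ∎

### 2.3 Several powers

Let $\mathcal M_r(L)$ be the set of nonzero integers $m=\sum_{i=1}^rh_ia^{n_i}$ with integers $n_i\ge0$ and $|h_i|\le b^L$. Zero coefficients are allowed. For $\xi\in[1,b)$ put
$$\mathcal L_r(L)=\{\log_a|m|:\ m\in\mathcal M_r(L),\ |m|\le a^N,\ w(\xi m)\le K\}.$$

**Proposition 5.** *Uniformly in $\xi$ and $L$, we have $\operatorname{cov}_L\mathcal L_r(L)\le\exp(C_r\log^2K)$.*

*Proof.* For $r=1$ we have $n_1\in E(\xi,K)$ and $\log_a|m|=n_1+O(L)$, so Proposition 4 applies.

Let $r\ge2$ and let $R$ be the bound for $r-1$. Order the exponents so that $n_1\ge n_2\ge\cdots$. Merging the first two terms shows that
$$m\in\mathcal M_{r-1}(L')\quad\text{whenever } L'\ge L+\theta(n_1-n_2)+1.\tag{4}$$
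Let $A=A(r)$ be large. By (4), those $m$ with $h_1=0$ or $n_1-n_2\le AL$ need only $O_r(R)$ intervals.

For any other $m$ we have $D<n_1-n_2\le2D$ for some $D\in\{AL,2AL,4AL,\dots\}$. Since $A$ is large,
$$|m-h_1a^{n_1}|\le rb^La^{n_1-D}\le a^{n_1-D/2}\le a^{n_1}/2.\tag{5}$$
Hence $\log_a|m|=n_1+O(L)$ and $D<n_1\le N+1$. So only $O(\log N)$ values of $D$ occur.

Fix $D$. Apply the induction hypothesis with $L'\asymp D$, using (4). It confines $n_1$ to $O(R)$ intervals $[n_0,n_0+D/4]$, with integers $n_0\ge0$.

Fix one of these, and choose $k\ge0$ such that $\xi'=\xi a^{n_0}b^{-k}\in[1,b)$. By (5),
$$|\xi mb^{-k}-h_1\xi'a^{n_1-n_0}|\le ba^{-D/4}\le1.$$
Lemma 1(d) now gives $n_1-n_0\in E(\xi',2K+3)$. By Proposition 4, this confines $n_1$, and hence $\log_a|m|$, to $\exp(O(\log^2K))$ intervals of length $L$. Summing over $n_0$ and $D$ completes the induction. ∎

To remove the restriction on the size of $m$, we use Stewart's theorem [St] in the form given in [Bu, Theorem 6.9]. There is $c=c(a,b)$ such that every integer $m\ge20$ satisfies
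$$\mathrm{DC}_a(m)+\mathrm{DC}_b(m)\ge\frac{\log\log m}{\log\log\log m+c}-1.\tag{6}$$

**Theorem 6.** *Let $r\ge1$, $K\ge2$ and $\xi\in[1,b)$. There is a set $\mathcal E_r(K,\xi)$ of at most $\exp(C_r\log^2K)$ integers with the following property. Suppose integers $h_i,n_i$ satisfy*
$$m=\sum_{i=1}^rh_ia^{n_i}\ne0,\qquad n_i\ge0,\qquad|h_i|\le b^K,\qquad w(\xi m)\le K.$$
*If $\xi\ne1$, suppose also that all $n_i\le e^K$. Then:*

(i) *$n_i\in\mathcal E_r(K,\xi)$ for some $i$ with $h_i\ne0$;*

(ii) *if $r=2$ and $\xi=1$, this holds for every $i$ with $h_i\ne0$.*

*Proof.* The hypotheses weaken as $K$ grows, so we may assume $K$ is large in terms of $r$. Put $N=e^{K^2}$.

We first check that $|m|\le a^N$. For $\xi\ne1$ this is immediate. For $\xi=1$, Lemma 1(e) gives $\mathrm{DC}_b(|m|)\le2K$. Lemma 1(d) and (e), applied in base $a$, give $\mathrm{DC}_a(|m|)\ll_rK$. So for $|m|\ge20$, (6) yields $\log\log|m|\ll_rK\log K$, which suffices.

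(i) Put $\Gamma(K)=\log_a(2rb^K)$. Let $\mathcal N(K)$ be the set of integers within $\Gamma(K)$ of $\mathcal L_r(K)$. By Proposition 5, $\#\mathcal N(K)\le\exp(O_r(\log^2K))$.

Suppose no $n_i$ with $h_i\ne0$ is within $\Gamma(K)$ of $\log_a|m|$. The terms with smaller exponents then total at most $|m|/2$ in absolute value. The terms with larger exponents total either $0$ or at least $2|m|$ in absolute value, by divisibility. Both cases are impossible. So $\mathcal N(K)$ satisfies (i).

(ii) It suffices to show that only $\exp(O(\log^2K))$ exponents ever occur with a nonzero coefficient. If $h_1h_2=0$ or $|n_1-n_2|\le\Gamma(K)$, these exponents are within $\Gamma(K)$ of $\mathcal N(K)$.

Consider the remaining solutions, with $h_1h_2\ne0$ and $n_1-n_2>\Gamma(K)$. For these, $\frac34a^{n_1}\le|m|\le2b^Ka^{n_1}$, so $n_1\in\mathcal N(K)$.

Fix $n_1$. Among these solutions choose one, $m'=h_1'a^{n_1}+h_2'a^{n_2'}$, with $n_2'$ least. For any other such solution $m$, put
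$$m^*=h_1'm-h_1m'=h_1'h_2a^{n_2}-h_1h_2'a^{n_2'}.$$
Let $K'=9K^2$. The two coefficients of $m^*$ are nonzero and at most $b^{K'}$ in absolute value. Lemma 1(d) gives $w(m^*)\le K'$.

Either $0\le n_2-n_2'\le\Gamma(K')$, or the first term of $m^*$ dominates as above, so that $m^*\neq0$ and $n_2\in\mathcal N(K')$. Thus each $n_1$ allows only $\exp(O(\log^2K))$ values of $n_2$. ∎

## 3. Shrinking targets

For $\xi\in[1,b)$ and $z\in\mathbb R^d$, let $\mu_{\xi,z}$ be the law of $z+\xi x$ modulo $\mathbb Z^d$. Thus $\mu=\mu_{1,0}$.

We first record a standard Fourier estimate; compare [CY, §2]. The differences of possible values of $X_1$ generate a subgroup of $\mathbb Z^d$ containing $t\mathbb Z^d$ for some integer $t\ge1$. Hence $\varphi(v)=|\mathbb Ee^{2\pi iv\cdot X_1}|$ equals $1$ only if $tv\in\mathbb Z^d$. By compactness there is $c_0>0$ such that $\varphi(v)\le e^{-c_0}$ whenever $\|tv_j\|\ge\eta$ for some $j$. So for $\mathbf m\in\mathbb Z^d$ and each coordinate $j$,
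$$|\widehat{\mu_{\xi,z}}(\mathbf m)|=\prod_{k\ge1}\varphi(\xi\mathbf mb^{-k})\le e^{-c_0w(\xi tm_j)}.\tag{7}$$

The next estimate is crude, but it holds at exceptional times too.

**Lemma 7.** *There is $\kappa\in(0,1]$ such that for all real $\rho\ge1$ and $z$, every coordinate $x_j$ of $x$, and every arc $I$,*
$$\mathbb P(z+\rho x_j\in I \bmod 1)\ll|I|^\kappa.$$

*Proof.* Conditioning on the first $\lfloor\log_b\rho\rfloor$ digits reduces to the case $\rho\in[1,b)$. Then $x_j$ must lie in one of $O(1)$ intervals of length at most $|I|$. The digits of $x_j$ are not constant, so each string of $l$ digits has probability at most $p^l$ for some fixed $p<1$. An interval of length $b^{-l}$ is compatible with at most three initial strings of length $l$. ∎

Let $\mathcal B(K)$ be the set of integers within $K/\theta$ of $\mathcal E_2(K,1)$. Then $\#\mathcal B(K)\le\exp(C\log^2K)$.

**Proposition 8.** *There are constants $c_r>0$ such that the following hold for all $K\ge2$.*

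(a) *Let $n_1,\dots,n_r\ge0$ lie outside $\mathcal E_r(K,\xi)$, with all $n_i\le e^K$ if $\xi\ne1$. Then, uniformly in $\xi$, $z$ and the boxes $B_i$,*
$$\Big|(\mu_{\xi,z}-\lambda)\Big(\bigcap_{i=1}^rT^{-n_i}B_i\Big)\Big|\ll_re^{-c_rK}.$$

(b) *If at least one of $n,n'$ lies outside $\mathcal B(K)$, then $\beta_{n,n'}\ll e^{-c_2K}$.*

*Proof.* We may assume $K$ is large; in (b) take $r=2$. Put $H=\lceil e^{\delta K}\rceil$, with $\delta=\delta(r)>0$ so small that
$$tH\le b^K,\qquad(2H+1)^{dr}\le e^{c_0K/2}.$$

For a box $B$, let $P_B$ be the convolution of $1_B$ with the product Fejér kernel of degree $H$. Then $0\le P_B\le1$, and its Fourier coefficients are bounded by $1$ and supported in $[-H,H]^d$. Moreover $|1_B-P_B|\ll H^{-1/2}$, except where some coordinate is within $H^{-1/2}$ of an endpoint of the corresponding side of $B$. By Lemma 7, for every $n\ge0$ and $\nu\in\{\mu_{\xi,z},\lambda\}$,
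$$\int|1_B-P_B|\circ T^n\,d\nu\ll H^{-\kappa/2}.$$
So in both parts we may replace the indicators by these polynomials. After expanding, it suffices to bound the contribution of each tuple of characters by $O(e^{-c_0K})$.

(a) A tuple has total frequency $\mathbf m=\sum_i\mathbf h_ia^{n_i}$, with $\mathbf h_i\in[-H,H]^d$. If $\mathbf m=0$, its two integrals agree. Otherwise its Lebesgue integral vanishes and some $m_j$ is nonzero. Theorem 6(i) gives $w(\xi tm_j)>K$, and (7) applies.

(b) Say $n\notin\mathcal B(K)$. For a near pair, $|n-n'|\le K/\theta$, both times lie outside $\mathcal E_2(K,1)$. Apply (a) to $(n,n')$, $(n,n)$ and $(n',n')$.

For a far pair, $|n-n'|>K/\theta$, we must compare
$$\widehat\nu(\mathbf ha^n+\mathbf h'a^{n'})-\widehat\nu(\mathbf ha^n)\,\widehat\nu(\mathbf h'a^{n'})\tag{8}$$
for $\nu=\mu$ and $\nu=\lambda$. If $\mathbf h=0$, both values are zero. Otherwise choose a coordinate $j$ with $h_j\ne0$. Since $a^{|n-n'|}>b^K\ge H$, we have $h_ja^n+h_j'a^{n'}\ne0$. So (8) vanishes for $\lambda$. Theorem 6(ii) gives
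$$w(th_ja^n)>K,\qquad w(th_ja^n+th_j'a^{n'})>K.$$
By (7), the value of (8) for $\mu$ is at most $2e^{-c_0K}$ in modulus. ∎

**Proof of Theorem B.** For a pair $(n,n')$, let $K\ge2$ be least with $n,n'\in\mathcal B(K)$. Then $\beta_{n,n'}\ll e^{-c_2K}$. This is trivial if $K=2$, and follows from Proposition 8(b) at $K-1$ otherwise. If there is no such $K$, then $\beta_{n,n'}=0$. Hence
$$\sum_{n,n'}\beta_{n,n'}\ll\sum_{K\ge2}(\#\mathcal B(K))^2e^{-c_2K}\le\sum_{K\ge2}e^{2C\log^2K-c_2K}<\infty.$$
The same argument, with Proposition 8(a), gives $\sum\alpha_n<\infty$. ∎

**Proof of Theorem A.** Put $A_n=T^{-n}B_n$. By Theorem B, $\sum_{n\le N}\mu(A_n)=\Psi(N)+O(1)$. The Borel–Cantelli lemma gives the convergence case.

For arcs $I,I'$ and $g\ge0$, the set $T^{-g}I'$ has period $a^{-g}$. Therefore
$$\big|\lambda(I\cap T^{-g}I')-|I||I'|\big|\le a^{-g}|I'|.$$
Taking products over coordinates gives $|\operatorname{Cov}_\lambda(A_n,A_{n'})|\ll a^{-(n'-n)}\lambda(B_{n'})$ for $n\le n'$.

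Set $\phi_n=\lambda(B_n)+\alpha_n+\sum_{n'}\beta_{n,n'}$. Then for every finite interval $J$ of positive integers,
$$\mu(A_n)\le\phi_n,\qquad\int\Big(\sum_{n\in J}(1_{A_n}-\mu(A_n))\Big)^2d\mu\ll\sum_{n\in J}\phi_n.\tag{9}$$
Put $\Phi(N)=\sum_{n\le N}\phi_n$. The quantitative Borel–Cantelli lemma [Ha, Lemma 1.5] states that if (9) holds and $\Phi(N)\to\infty$, then almost everywhere
$$\sum_{n\le N}1_{A_n}=\sum_{n\le N}\mu(A_n)+O\big(\Phi(N)^{1/2}(\log\Phi(N))^{3/2+\varepsilon}\big).$$
By Theorem B, $\Phi(N)=\Psi(N)+O(1)$. ∎

## 4. The invariance principle

From now on $d=1$. For a finite set $J$ of nonnegative integers and an arc $I$, put
$$Z(J,I;v)=\sum_{n\in J}\big(1_I(T^nv)-|I|\big).$$
For $N\ge3$ write $\mathcal E_r^N(\xi)=\mathcal E_r(\lceil\log^2N\rceil,\xi)$. For fixed $r$ this set has $N^{o(1)}$ elements. For times in $[0,N]$ outside it, the error in Proposition 8(a) is smaller than any fixed negative power of $N$.

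### 4.1 Fluctuation bounds

**Lemma 9.** *Let $r\ge2$ be even, $\varepsilon>0$, $J\subset[0,N]$, and $\nu\in\{\mu_{\xi,z},\lambda\}$. For every arc $I$,*
$$\|Z(J,I;\cdot)\|_{L^r(\nu)}\ll_{r,\varepsilon}N^\varepsilon\big(1+\sqrt{\#J\,|I|}\big).\tag{10}$$
*Moreover, for $\nu$-almost every $v$, uniformly over $N$, integer intervals $J\subset[0,N]$ and arcs $I$,*
$$|Z(J,I;v)|\ll_{v,\varepsilon}N^\varepsilon\big(1+\sqrt{\#J\,|I|}\big).\tag{11}$$

*Proof.* First take $\nu=\lambda$ and put $g=\lceil\log^2N\rceil$. Rounding the endpoints of $I$ to $a^{-g}\mathbb Z$ changes the norm by $O(Na^{-g/r})=O_r(1)$. After rounding, the terms in each residue class of $n$ modulo $g$ are independent.

By Rosenthal's inequality [Ro], a sum of independent centred variables bounded by $1$, with total variance $V$, has $L^r$ norm $O_r(1+\sqrt V)$. Summing over the $g$ classes proves (10) for $\lambda$.

For $\mu_{\xi,z}$, delete $\mathcal E_r^N(\xi)$ from $J$. This changes $Z$ by at most $N^{o(1)}$. Expand the $r$-th power of the remaining sum. By Proposition 8(a), its integral differs from the Lebesgue integral by $O_r(1)$. This proves (10).

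For (11), there are $O(N^4)$ pairs $(J,I)$ in which $I$ is half-open with endpoints in $N^{-1}\mathbb Z$. Apply (10) with $\varepsilon/2$ and large $r$, then Markov's inequality and the Borel–Cantelli lemma. Any other arc lies between two such arcs (the inner one possibly empty) whose lengths differ by $O(1/N)$. This costs $O(1)$. ∎

### 4.2 Proof of Theorem C

Let $\mathcal F_k=\sigma(X_1,\dots,X_k)$, and let $x^{(k)}=\sum_{l\le k}X_lb^{-l}$.

**Step 1: blocks.** Put $N_i=\sum_{1\le j<i}j^{100}$, and call $[N_i,N_{i+1})$ the $i$-th block. We consider only $i\ge i_0$, with $i_0$ large. A quantity is *negligible* if it is $O_A(i^{-A})$ for every $A$.

For a given $i$, set
$$\ell=i^{52},\qquad M=i^{48},\qquad\tau=i^{46},\qquad g=\lceil\log^2\ell\rceil.$$
Let $q$ be the power of $a$ in $[i^3,ai^3)$. Divide $\mathbb T$ into the *cells* $I_l=[l/q,(l+1)/q)$, for $0\le l<q$. For $0\le j\le M$ put
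$$n_j=N_i+j\ell,\qquad k_j=\lfloor\theta n_j\rfloor,\qquad\xi_j=a^{n_j}b^{-k_j}\in[1,b).$$
For $j<M$ define the deterministic set of times
$$J_j=\{n_j+n:\ 0\le n<\ell-g,\ n\notin\mathcal E_2^\ell(\xi_j)\},$$
and the vectors
$$W_j(v)=\big(Z(J_j,I_l;v)\big)_{l<q}\in\mathbb R^q,\qquad Y_i(v)=\sum_{j<M}W_j(v).$$
The sets $J_j$ omit at most $M\ell^{o(1)}\ll i^{49}$ times from the block.

Since $g\ge\log_aq$, the vectors $W_j$, over all $j$ and all blocks, depend on disjoint sets of base-$a$ digits. So they are independent under $\lambda$. Let $\Lambda_i$ be the law of $Y_i$ under $\lambda$.

**Step 2: conditional moments.** Given $\mathcal F_{k_j}$, the point $T^{n_j}x$ has law $\mu_{\xi_j,z}$ for some $z$.

Put $\widetilde W_j=W_j(x^{(k_{j+1})})$, which is $\mathcal F_{k_{j+1}}$-measurable. For $n\in J_j$ we have $|a^nx-a^nx^{(k_{j+1})}|\le ba^{-g}$. So $\widetilde W_j\neq W_j(x)$ only if some such $T^nx$ is within $ba^{-g}$ of a cell endpoint. Lemma 7 gives
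$$\mathbb P\big(\widetilde W_j\ne W_j(x)\mid\mathcal F_{k_j}\big)\ll\ell qa^{-\kappa g},\tag{12}$$
which is negligible.

Let $W_0^*,\dots,W_{M-1}^*$ have the Lebesgue laws of the $W_j$, and be independent of each other and of $x$. By Proposition 8(a) and (12), the first and second moments of $\widetilde W_j$ given $\mathcal F_{k_j}$ differ negligibly from those of $W_j^*$. By (10) with $r=4$, and (12),
$$\mathbb E\big(\|\widetilde W_j\|_1^3\mid\mathcal F_{k_j}\big)+\mathbb E\|W_j^*\|_1^3\ll(q\sqrt\ell)^3.$$
These estimates are uniform over the atoms of $\mathcal F_{k_j}$.

**Step 3: replacement.** Fix a smooth probability density supported in $[-1,1]$. For a closed set $A\subset\mathbb R^q$, let $A^\tau$ be its closed $\tau$-neighbourhood in the supremum norm. Let $\chi$ be the convolution of $1_{A^\tau}$ with the $q$-fold product of our density, rescaled to $[-\tau,\tau]^q$. Then $1_A\le\chi\le1_{A^{2\tau}}$. Each partial derivative of $\chi$ of order $k\le3$ is $O(\tau^{-k})$, uniformly in $q$ and $A$.

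Put $\widetilde Y_i=\sum_j\widetilde W_j$ and $V_j=\sum_{l<j}\widetilde W_l+\sum_{l>j}W_l^*$. Then
$$\chi(\widetilde Y_i)-\chi\Big(\sum_jW_j^*\Big)=\sum_j\big(\chi(V_j+\widetilde W_j)-\chi(V_j+W_j^*)\big).$$
Expand the $j$-th summand to second order about $V_j$. Condition on $\mathcal F_{k_j}$ and $(W_l^*)_{l>j}$, which determine $V_j$. By Step 2, the linear and quadratic terms contribute negligibly. The remainders total
$$\ll M(q\sqrt\ell/\tau)^3\ll i^{48}\,i^{3(3+26-46)}=i^{-3}.$$
Writing $\mathcal G_i=\mathcal F_{\lfloor\theta N_i\rfloor}$, we conclude that
$$\mathbb P(\widetilde Y_i\in A\mid\mathcal G_i)\le\Lambda_i(A^{2\tau})+O(i^{-3})\quad\text{for all closed }A.\tag{13}$$

**Step 4: coupling.** Strassen's theorem [Du, Theorem 11.6.2] says the following. If two laws satisfy $P(A)\le Q(A^\sigma)+\delta$ for all closed $A$, then they have a coupling in which the distance exceeds $\sigma$ with probability at most $\delta$.

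Apply this to (13) on each atom of $\mathcal G_i$; all the laws involved have finite support. Using a fresh independent uniform variable $U_i$, we obtain a vector $Y_i^*$ that is a function of the atom, $\widetilde Y_i$ and $U_i$. It has conditional law $\Lambda_i$ on each atom, and
$$\mathbb P\big(\|\widetilde Y_i-Y_i^*\|_\infty>2i^{46}\big)\ll i^{-3}.$$

The vector $\widetilde Y_i$ is $\mathcal G_{i+1}$-measurable. Hence the earlier vectors $Y_j^*$, $j<i$, are determined by $\mathcal G_i$ and $(U_j)_{j<i}$. Given these data, $Y_i^*$ still has law $\Lambda_i$. So the $Y_i^*$ are independent, and the sequence $(Y_i^*)$ has the same law as $(Y_i)$ under $\lambda$.

Sampling from the regular conditional distribution of $\lambda$ given $(Y_i)$, we obtain $y\sim\lambda$ with $Y_i(y)=Y_i^*$ for all $i\ge i_0$. By (12) and the Borel–Cantelli lemma, almost surely
$$\|Y_i(x)-Y_i(y)\|_\infty\le2i^{46}\quad\text{for all large }i.\tag{14}$$

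**Step 5: conclusion.** Fix an outcome for which (14) holds and both $x$ and $y$ satisfy (11) with $\varepsilon=1/2000$.

Consider the $i$-th block. Any arc $I$ is a union of cells and at most two arcs of length at most $1/q$. For the union of cells, the visit counts of $x$ and $y$ differ by $O(q\tau+i^{49})=O(i^{49})$, by (14) and the bound on omitted times. For each short arc, (11) bounds the difference by $O(i^{101\varepsilon}\sqrt{i^{100}/q})=O(i^{49})$.

Now let $N_i\le N<N_{i+1}$, so that $N\asymp i^{101}$. The complete blocks contribute $O(i^{50})$ in total. By (11), the last, incomplete block contributes $O(N^\varepsilon i^{50})$. Uniformly in $I$, the difference is therefore
$$O(N^{50/101+\varepsilon})=O(N^{1/2-1/250}).\qquad∎$$

**Proof of Corollary D.** Write $f$ as a difference of bounded monotone functions on $[0,1)$ and integrate over their superlevel sets, which are arcs. Theorem C gives, almost surely,
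$$\sum_{n<N}f(T^nx)-\sum_{n<N}f(T^ny)=o(\sqrt N).$$
Part 1 now follows from the same central limit theorem for $\lambda$ [Ka, HK]. Theorem C also gives $ND_N(x)-ND_N(y)=o(\sqrt N)$ almost surely, so part 2 follows from [Fu]. ∎

## References

[ABCY] D. Allen, S. Baker, S. Chow, H. Yu, *A note on dyadic approximation in Cantor's set*, Indag. Math. 34 (2023).

[ACY] D. Allen, S. Chow, H. Yu, *Dyadic approximation in the middle-third Cantor set*, arXiv:2005.09300.

[Ba] S. Baker, *Approximating elements of the middle third Cantor set with dyadic rationals*, arXiv:2203.12477.

[Bn] P. Bandi, *Averaged Fourier estimates and dyadic approximation on the Cantor set*, arXiv:2606.27034.

[BP] I. Berkes, W. Philipp, *Approximation theorems for independent and weakly dependent random vectors*, Ann. Probab. 7 (1979).

[Bu] Y. Bugeaud, *Distribution Modulo One and Diophantine Approximation*, Cambridge Univ. Press, 2012.

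[Ca] J. W. S. Cassels, *On a problem of Steinhaus about normal numbers*, Colloq. Math. 7 (1959).

[CF] J. Chaika, S. Fairchild, *Shrinking rates of horizontal gaps for generic translation surfaces*, arXiv preprint, July 2022.

[CY] S. Chow, H. Yu, *On a conjecture of Velani*, arXiv:2610.28839.

[DLWW] X.-R. Dai, B. Li, B. Wang, Y.-F. Wu, *Metric results for dyadic approximation on the middle-third Cantor set*, arXiv:2606.25305.

[Du] R. M. Dudley, *Real Analysis and Probability*, Cambridge Univ. Press, 2002.

[Fu] K. Fukuyama, *The law of the iterated logarithm for discrepancies of $\{\theta^nx\}$*, Acta Math. Hungar. 118 (2008).

[Ha] G. Harman, *Metric Number Theory*, Oxford Univ. Press, 1998.

[HK] F. Hofbauer, G. Keller, *Ergodic properties of invariant measures for piecewise monotonic transformations*, Math. Z. 180 (1982).

[Ho] M. Hochman, *A short proof of Host's equidistribution theorem*, arXiv:2103.08938.

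[Ka] M. Kac, *On the distribution of values of sums of the type $\sum f(2^kt)$*, Ann. of Math. 47 (1946).

[Ph] W. Philipp, *Some metrical theorems in number theory*, Pacific J. Math. 20 (1967).

[PVZZ] A. Pollington, S. Velani, A. Zafeiropoulos, E. Zorin, *Inhomogeneous Diophantine approximation on $M_0$-sets with restricted denominators*, Int. Math. Res. Not. (2022).

[Ro] H. P. Rosenthal, *On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables*, Israel J. Math. 8 (1970).

[Sc] W. M. Schmidt, *On normal numbers*, Pacific J. Math. 10 (1960).

[St] C. L. Stewart, *On the representation of an integer in two different bases*, J. Reine Angew. Math. 319 (1980).
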